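\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{\textbf{Remarks}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Stability and instability of Lamb dipoles without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q31, 76B47, 37K45}
\keywords{Lamb dipole, Euler equations, orbital stability, nonlinear instability, adiabatic invariant}

\begin{abstract}
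The Lamb dipole is an orbitally stable solution of the two-dimensional Euler equations under perturbations that are odd across its axis. We prove that it is nonlinearly unstable once this symmetry is dropped. There are smooth compactly supported data, arbitrarily close to the dipole in $L^1\cap L^\infty$ and in the impulse norm, whose solutions move a fixed $L^2$-distance away from all of its translations, rotations and rescalings. We also prove that this can only happen slowly. With no symmetry, sign or moment condition, a bounded perturbation of size $\delta$ in $L^1\cap L^2$ stays small modulo rigid motions up to the time $\delta^{-6/5}$. If it is odd, it stays of size $\delta|\log\delta|^{1/2}$ forever.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lamb dipoles}

We identify $\R^2$ with $\C$ and study the vorticity equations
\begin{equation}\label{euler}
\partial_t\zeta+v\cdot\nabla\zeta=0,\qquad v=\nabla^\perp G\zeta,\qquad \zeta|_{t=0}=\zeta_0,
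\end{equation}
where $\nabla^\perp=(\partial_2,-\partial_1)$ and $G\zeta=-(2\pi)^{-1}\log|\cdot|*\zeta$. For $\zeta_0\in L^1\cap L^\infty(\R^2)$ there is a unique global solution, which is transported by an area-preserving flow. For compactly supported data, the energy $E[\zeta]=\frac12\int\zeta G\zeta$ and the moments $\int x\zeta$ and $\int|x|^2\zeta$ are conserved \cite{MB}.

Let $J_n$ be the Bessel function of order $n$, let $c_0=3.83\ldots$ be the first positive zero of $J_1$, and put $\lambda=c_0^2$. We write $B_r=\{|x|<r\}$ and $B=B_1$. The dipole of Chaplygin and Lamb (see \cite{MV}), scaled to have unit radius and unit speed, is
\begin{equation}\label{lamb}
\omega_L=\lambda\Psi_L1_B,\qquad
\Psi_L=G\omega_L-x_2=\begin{cases}-\dfrac{2J_1(c_0r)}{c_0J_0(c_0)}\sin\theta,& r\le1,\\[8pt] -(r-r^{-1})\sin\theta,& r>1.\end{cases}
\end{equation}
The function $\omega_L(x_1-t,x_2)$ solves \eqref{euler}, and $\int x_2\omega_L=2\pi$. We denote the orbit of a function under rigid motions, and the set of Lamb dipoles of all sizes and strengths, by
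\[
\mathcal O(\omega)=\{\omega(c\,\cdot+b)\mid b\in\C,\ |c|=1\},\qquad
\mathcal L=\{k\omega_L(c\,\cdot+b)\mid k\in\R,\ b\in\C,\ c\in\C\setminus\{0\}\}.
\]

Abe and Choi \cite[Theorem 1.1]{AC} proved that $\omega_L$ is stable up to translation in the norm $\|\cdot\|_2+\|x_2\cdot\|_1$, for data of bounded mass that are odd in $x_2$ and satisfy $x_2\zeta_0\ge0$. See \cite{BNL} for an earlier theorem on vortex pairs, and also \cite{Wang}. The bound on the mass was removed by Abe, Choi and Jeong \cite{ACJ}, and Li, Song and Zhou \cite{LSZ} made the estimate quantitative. Abe, Choi, Jeong and Qin \cite{ACJQ} recently removed the sign condition, for bounded odd data such that $\int_{|x|>1}|x||\zeta_0|$ is also small.

All these theorems require the odd symmetry. Without it, the known results are linear: spectral stability \cite{LSZ,NV} and polynomial bounds for the linearized flow \cite{NV}. The nonlinear problem is listed as open in \cite{LSZ,NV,ACJQ}. Numero and Ventura \cite{NV} formulate it as the question of whether perturbations that are small in $L^1\cap L^p$, $p>2$, stay small in $L^2$. The linear theory suggests that solutions only drift along $\mathcal L$.

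Our first result confirms this picture over a long time interval.

\begin{thm}\label{T1}
For $M>0$ there exist $\delta_0,C>0$ with the following property. If $0<\delta\le\delta_0$, $\|\zeta_0\|_\infty\le M$ and $\|\zeta_0-\omega_L\|_1+\|\zeta_0-\omega_L\|_2\le\delta$, then
\[
\inf_{\omega\in\mathcal O(\omega_L)}\|\zeta(t)-\omega\|_{L^1\cap L^2}\le C\delta|\log\delta|^{1/2}(1+\delta t)\qquad\text{for }0\le t\le\delta^{-6/5}.
\]
If in addition $\zeta_0$ is odd in $x_2$, then
\[
\inf_{b\in\R}\|\zeta(t)-\omega_L(\cdot+b)\|_{L^1\cap L^2}\le C\delta|\log\delta|^{1/2}\qquad\text{for all }t\ge0.
\]
\end{thm}

Our main result is that stability for all time is false without the symmetry, even if the sign condition and the weighted norm of \cite{AC} are retained.

\begin{thm}\label{T2}
There exists $\varepsilon_0>0$ such that for every $\delta>0$ there are $T>0$ and $\zeta_0\in C_c^\infty(\R^2)$ with
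\begin{equation}\label{data}
x_2\zeta_0\ge0,\qquad \|\zeta_0-\omega_L\|_1+\|\zeta_0-\omega_L\|_\infty+\|x_2(\zeta_0-\omega_L)\|_1\le\delta,
\end{equation}
for which the solution of \eqref{euler} satisfies
\[
\inf_{\omega\in\mathcal L}\|\zeta(T)-\omega\|_2\ge\varepsilon_0.
\]
\end{thm}

\begin{rems}
(i) Rotations are needed in Theorem \ref{T1}, because $\omega_L+\delta1_B$ moves rigidly along a circle with angular velocity $\delta/2$ \cite{NV}. The theorem covers about $\delta^{-1/5}$ such revolutions. In the odd case it gives the $L^1\cap L^2$ stability of \cite{ACJQ} with no weighted assumption, and with a rate that is optimal up to the logarithm.

\noindent(ii) Theorem \ref{T2} answers the question of \cite{NV} in the negative for every $p$. Our perturbations contain two weak vortices far from the dipole. They are not small in energy or in the norm $\||x|\cdot\|_1$. We do not decide whether stability holds for all time in such stronger topologies, and we do not claim that the exponent $6/5$ is optimal.
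\end{rems}

\subsection{Energy transfer}

Theorem \ref{T2} follows from a more precise statement. An arbitrarily small perturbation can turn the Lamb dipole into a fixed slower dipole.

\begin{thm}\label{T3}
There is a compactly supported continuous traveling wave $\omega_*$ of \eqref{euler}, with speed less than $1$ and with the same $L^p$-norms as $\omega_L$, such that the following holds. For every $\delta>0$ there are $T>0$ and $\zeta_0\in C_c^\infty(\R^2)$ satisfying \eqref{data} and
\[
\inf_{\omega\in\mathcal O(\omega_*)}\|\zeta(T)-\omega\|_{L^1\cap L^\infty}\le\delta.
\]
\end{thm}

We outline the mechanism. Two vortices of circulation $\gamma$ at distance $\ell$ have interaction energy $-(2\pi)^{-1}\gamma^2\log\ell$. However small $\gamma$ is, they release an energy of order one if $\ell$ grows by a factor $e^{c/\gamma^2}$. We take such a co-rotating pair with $\ell\sim L\gg1$, and give the dipole the total circulation $-L^{-7}$. The dipole then runs along a circle of radius $\sim L^7$. Once in each revolution it passes the pair at a distance $\sim L^2$ and receives an energy $\sim-L^{-4}\sin\varphi_n$, where $\varphi_n$ is the phase of the pair at the $n$th passage. The phases obey
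\[
\varphi_{n+1}-2\varphi_n+\varphi_{n-1}=K_n\sin\varphi_n+o(L),\qquad K_n\sim L.
\]
As for the standard map near its anti-integrable limit \cite{AA}, one can prescribe an interval for every $\varphi_n$ modulo $2\pi$. We make the dipole gain energy at each of about $L^4$ passages.

The main difficulty is to justify this picture for \eqref{euler} over a time of order $L^{11}$. We first replace $\omega_L$ by a nearby smooth dipole whose support avoids the separatrix. We continue it, among its rearrangements, over a range of speeds that does not depend on the quality of the approximation. An explicit inequality shows that the region inside the separatrix grows along this branch, so the support never meets the separatrix. We then construct approximate solutions of arbitrarily high order, in the manner of slow manifold theory \cite{MacKay}; see \cite{DDMP,DG} for high-order expansions of vortex pairs. Arnold's quadratic form \cite{AK} does not control the error for long enough, since its coefficients have a large total variation in time. We replace it by an adiabatic invariant of arbitrarily high order, obtained by integrating a parametrix. This adapts the construction of adiabatic projections in quantum mechanics \cite{Nenciu,Sj}.

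For Theorem \ref{T1} we use a Lyapunov functional with modulation, as in \cite{Weinstein,LSZ}, but localized near the dipole. Its variation is integrated along particle paths, an idea taken from \cite{AJY,ACJQ}.

Section 2 treats the quadratic form of the Lamb dipole, and Section 3 proves Theorem \ref{T1}. Section 4 constructs the branch of smooth dipoles. Section 5 shows that widely separated vortices keep their shapes for a polynomially long time. Section 6 derives the return map and proves Theorems \ref{T3} and \ref{T2}. Sections 4--6 are independent of Section 3.

\section{A quadratic form}

Both theorems rest on the positivity of the form
\[
Q_L(h)=\lambda^{-1}\|h\|_2^2-\int hGh
\]
on the space $\mathcal X_L$ of all $h\in L^2(B)$ such that $\int hF(\Psi_L)=0$ for every $F\in C(\R)$. Rigid motions are removed by the conditions
\begin{equation}\label{mom}
\int x_1h=\int x_1x_2h=\int|x|^2h=0.
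\end{equation}
The diagonalization by Bessel functions below is also used in \cite{LSZ,NV}. We write $h_{\ge3}$ for the part of $h$ with angular frequencies $n\ge3$.

\begin{lem}\label{LQ}
If $0\ne h\in\mathcal X_L$ satisfies \eqref{mom}, then $Q_L(h)>0$ and $Q_L(h)\ge\frac1{45}\|h_{\ge3}\|_2^2$.
\end{lem}

\begin{proof}
The form is diagonal with respect to $1,\cos n\theta,\sin n\theta$, so we treat the components of $h$ separately. The positive zeros $j_{n,k}$ of $J_n$ increase with $n$, and $j_{0,1}<c_0<4<5<j_{2,1}<j_{0,2}$.

If $Gf=\kappa^{-2}f$ in $B$ and $f$ has frequency $n\ge1$, then its radial part is a multiple of $J_n(\kappa r)$. Matching with $r^{-n}$ at $r=1$ gives $J_{n-1}(\kappa)=0$. Hence the frequencies $n\ge3$ contribute at least $(\frac1{16}-\frac1{25})\|h_{\ge3}\|_2^2\ge\frac1{45}\|h_{\ge3}\|_2^2$. For $n=2$ the form is nonnegative, and it vanishes only for the radial part $J_2(c_0r)$.

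The radial component of $h$ has mean zero. Under this constraint a maximizer of $\int fGf/\|f\|_2^2$ is $J_0(\kappa r)$ with $J_1(\kappa)=0$, and the maximum is $\kappa^{-2}$. So the form is nonnegative, and it vanishes only on multiples of $J_0(c_0r)$. The $\cos\theta$ component is orthogonal to $x_1$. The same argument gives the condition $J_2(\kappa)=0$, so there the form is positive definite.

On the $\sin\theta$ sector, $Q_L$ is positive definite on a subspace of codimension one. The dipoles $\omega_\ell=\ell\omega_L(\ell\,\cdot)$ have constant $L^2$-norm and satisfy $\omega_\ell=\lambda\ell^2(G\omega_\ell-x_2)$ on their supports. Differentiating at $\ell=1$, we see that $h_*=\omega_L+x\cdot\nabla\omega_L$ satisfies
\[
\int h_*\omega_L=0,\qquad \lambda^{-1}h_*-Gh_*=2\lambda^{-1}\omega_L\quad\text{in }B.
\]
The $\sin\theta$ component $f$ of $h$ is orthogonal to $\omega_L$. If $Q_L(f)\le0$, then $Q_L\le0$ on the span of $f$ and $h_*$. Thus $f$ is a multiple of $h_*$ and $Q_L(f)=0$.

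This proves the lower bound, and shows that $Q_L(h)=0$ implies
\[
h=k_1J_0(c_0r)+k_2J_2(c_0r)\sin2\theta+k_3J_2(c_0r)\cos2\theta+k_4h_*.
\]
Since $\int_0^1r^3J_0(c_0r)\dd r=-2J_2(c_0)/c_0^2$ and $J_2>0$ on $(0,c_0]$, \eqref{mom} gives $k_1=k_2=0$. Letting $F$ concentrate at $\pm\max_B\Psi_L$, we find that $h$ vanishes at the two extremum points $\pm ir_0$ of $\omega_L$. At these points $h_*=\pm\max\omega_L$ and $\cos2\theta=-1$. Hence $k_3=k_4=0$.
\end{proof}

\section{Orbital stability}

We prove Theorem \ref{T1} by a continuity argument. Fix $T\le\delta^{-6/5}$ and put $n=1+\delta T$. In the odd case, let $T$ be arbitrary and put $n=1$. Set
\[
\varepsilon=C_*n\delta|\log\delta|^{1/2},\qquad \rho=\varepsilon|\log\delta|^{1/2}.
\]
Constants $C$ in this section depend only on $M$. We choose $C_*$ large and then $\delta_0$ small. In particular $\varepsilon^{13/10}\le\delta$.

\subsection{A moving frame}

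Fix a smooth cut-off function $0\le\chi\le1$ with $\chi=1$ on $B_3$ and $\spt\chi\subset B_4$. Set
\[
\omega(y,t)=\zeta(X(t)+e^{i\alpha(t)}y,t),\qquad h=\omega-\omega_L,\qquad\omega_c=\chi\omega.
\]
We choose $X,\alpha$ so that $\omega_c$, and hence $\chi h$, satisfies \eqref{mom}. At $\omega_L$, the derivative of these three moments with respect to $(\alpha,\re X,\im X)$ is $\operatorname{diag}(2\pi,-2\pi,-4\pi)$. The implicit function theorem therefore gives $C^1$ functions $X,\alpha$ as long as $\|h\|_2$ is small, and $\|h(0)\|_2\le C\delta$. For odd data, local uniqueness gives $\alpha=\im X=0$.

We work on an interval $[0,T']\subset[0,T]$ on which $\|h\|_2\le\varepsilon$, and we shall improve this bound. The equation becomes
\[
\partial_t\omega+b\cdot\nabla\omega=0,\qquad b=\nabla^\perp G\omega-U-i\dot\alpha y,\qquad U=e^{-i\alpha}\dot X.
\]

\begin{prop}\label{Pbasic}
Let $\mathcal Q(h)=(2\lambda)^{-1}\|h\|_2^2-E[\chi h]$. On $[0,T']$ we have
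\begin{gather}
\|\omega\|_{L^1(B^c)}\le2\delta,\label{mass}\\
\|\nabla Gh\|_\infty+\|\nabla G(\chi h)\|_\infty+|U-1|+|\dot\alpha|\le C\rho,\label{vel}\\
\|h\|_2^2\le C\mathcal Q(h)+C'\delta^2.\label{coer}
\end{gather}
\end{prop}

\begin{proof}
The function $\omega$ is within $\delta$ of a rearrangement $\bar\omega$ of $\omega_L$ in $L^1\cap L^2$. Since $|\omega_L|$ is comparable to $|x_2|(1-|x|)$ in $B$, we have $|\{0<|\omega_L|<s\}|\le Cs|\log s|$ for small $s$. Splitting $\bar\omega$ at the height $s=\varepsilon^{2/3}$ gives
\[
\|\omega\|_{L^1(B^c)}\le\delta+Cs^2|\log s|+s^{-1}(\varepsilon+\delta)^2\le2\delta.
\]
In particular $\|h\|_1\le C\varepsilon$. Splitting the Biot--Savart kernel at the radii $\delta$ and $1$, we bound the first two terms of \eqref{vel} by $C(\delta\|h\|_\infty+|\log\delta|^{1/2}\|h\|_2+\|h\|_1)\le C\rho$. Differentiating \eqref{mom} gives $\int\omega\,b\cdot\nabla(\chi q)=0$ for $q=y_1,y_1y_2,|y|^2$. This is a uniformly invertible linear system for $(U-1,\dot\alpha)$ with right-hand side $O(\rho)$.

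Since $|\mathcal Q(h)|\le C\|h\|_2^2$, for \eqref{coer} it suffices to find $k$ such that $\mathcal Q(h)\ge\|h\|_2^2/k$ whenever $k\delta\le\|h\|_2\le1/k$. Suppose that this fails for $h_k,\delta_k$, $k\to\infty$, and let $\hat h$ be a weak limit of $h_k/\|h_k\|_2$. By \eqref{mass} and $|\int h_k|\le\delta_k$, the function $\hat h$ is supported in $\overline B$ and has mean zero. It satisfies \eqref{mom}. If $F(0)=F'(0)=0$ and $F''$ is bounded, the conservation of $\int F(\zeta)$ gives $|\int F'(\omega_L)h_k|\le C_F(\delta_k+\|h_k\|_2^2)$. Hence $\hat h\in\mathcal X_L$. By compactness, $2E[\hat h]\ge\lambda^{-1}\ge\lambda^{-1}\|\hat h\|_2^2$. This contradicts Lemma \ref{LQ}.
\end{proof}

\subsection{Particle paths}

For a large constant $K$, put
\[
Z=\{|y|\ge2\}\cup\{|y|\ge1,\ |\Psi_L|\ge K\rho\},\qquad
\mathcal M(t)=\int_Z|\omega|\frac{|\nabla\Psi_L|}{|y|^2}\dd y.
\]
The next lemma expresses that a particle crosses $Z$ only once unless the dipole turns.

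\begin{lem}\label{Lpath}
If $|\alpha(t)-\alpha(t_1)|\le1/100$ on $[t_1,t_2]\subset[0,T']$, then $\int_{t_1}^{t_2}\mathcal M\dd t\le C\delta$.
\end{lem}

\begin{proof}
By \eqref{mass} and Fubini's theorem, it suffices to prove two facts about any path $\dot y=b$ that meets $Z$. First, it lies outside $B$ at $t_1$ or at $t_2$. Second, $\int1_Z(y)|\nabla\Psi_L(y)||y|^{-2}\dd t\le C$.

Let $\tilde y=e^{i(\alpha-\alpha(t_1))}y$. Since $|\nabla^\perp\Psi_L+1|=|y|^{-2}$ outside $B$, \eqref{vel} gives $|\dot{\tilde y}+1|\le1/2$ for $|y|\ge3/2$. Thus the half-plane $\{\tilde y_1\le-3/2\}$ is forward invariant, $\{\tilde y_1\ge3/2\}$ is backward invariant, and each contributes a bounded amount to the integral. It remains to follow the path from the first time at which $y\in Z$ and $|\tilde y_1|\le3/2$. If $|\tilde y_2|\ge5$ at this time, then within a time $6$ the path reaches the left half-plane or the time $t_2$, and meanwhile $|y|\ge2$.

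Otherwise $|y|\le6$ and $|\Psi_L(y)|\ge K\rho$ at this time. Outside $B$ write $f=y+1/y=\varphi-i\Psi_L$. Then $\nabla^\perp\Psi_L=-\nabla\varphi$ and
\[
|y|^2|\nabla\Psi_L|^2=|f^2-4|\ge\max\{|\varphi^2-4|,\,2|\Psi_L|\}.
\]
In the set $\{1<|y|<20,\ |\Psi_L|>K\rho/2\}$ we have $|b+\nabla\varphi|\le C\rho\ll|\nabla\Psi_L|$. Hence $\dot\varphi\le-\frac12|\nabla\Psi_L|^2$ there. As long as the path stays in this set,
\[
\int|\nabla\Psi_L|\dd t\le C\int_{-21}^{21}\frac{\dd\varphi}{|\varphi^2-4|^{1/2}}\le C,
\]
with $C$ independent of $K$. So $\Psi_L$ changes by at most $C\rho$, which is less than $K\rho/2$ if $K$ is large. The path can therefore leave the set only through $|y|=20$. At such a point $|\Psi_L|\le7$ and $\varphi\le7$, so $y_1\le-18$, and the path is in the left half-plane.
\end{proof}

\subsection{A localized functional}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $u=\nabla^\perp G((1-\chi)\omega)$ and $U'=U-u(0)$. Then $\|u\|_\infty\le C\rho$, and $|u-u(0)|\le C\mathcal M$ on $B_2$. For $q\in C^1(\overline{B_4})$,
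\begin{gather*}
\frac{\dd}{\dd t}\int\omega_cq=\int\omega_c(\nabla^\perp G\omega_c-U'-i\dot\alpha y)\cdot\nabla q+S(q),\\
S(q)=\int\omega q\,b\cdot\nabla\chi+\int\omega_c(u-u(0))\cdot\nabla q,\qquad|S(q)|\le C\mathcal M\|q\|_{C^1}.
\end{gather*}
Put $\mu=\int y_2\omega_c=2\pi+O(\varepsilon)$, and note that $|\int\omega_c|+\mathcal M\le C\delta$. Taking $q=y_1$, $|y|^2$ and $y_2$ in turn and using \eqref{mom}, we obtain
\begin{equation}\label{rot}
|\dot\alpha|\le C\delta,\qquad|\im U'|\le C\mathcal M,\qquad\dot\mu=S(y_2)+O(\delta\mathcal M).
\end{equation}
The invariance of $E$ under rigid motions gives $\frac{\dd}{\dd t}E[\omega_c]=S(G\omega_c)$. Now $G\omega_c-y_2=\Psi_L+G(\chi h)$. Moreover $\int\omega_L(u-u(0))\cdot\nabla\Psi_L=0$, because $\omega_L\nabla\Psi_L$ is the gradient of $\omega_L^2/2\lambda$. Therefore
\[
\frac{\dd}{\dd t}(E[\omega_c]-\mu)=\int\omega\Psi_L\,b\cdot\nabla\chi+O(\rho\mathcal M).
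\]
Choose a smooth function $g$ with $g=0$ on $[-K\rho,K\rho]$, $|g'|\le1$ and $|g(s)-s|\le2K\rho$. Let $\Psi^\rho=g(\Psi_L)1_{B^c}$. Since $|b\cdot\nabla\Psi^\rho|\le C\rho|\nabla\Psi_L|1_Z$ on $B_4$,
\[
\frac{\dd}{\dd t}\int\omega_c\Psi^\rho=\int\omega\Psi_L\,b\cdot\nabla\chi+O(\rho\mathcal M).
\]
It follows that
\[
\mathcal F=\frac1{2\lambda}\|\omega\|_2^2-E[\omega_c]+\mu+\int\omega_c\Psi^\rho\qquad\text{satisfies}\qquad|\dot{\mathcal F}|\le C\rho\mathcal M.
\]
Expanding around $\omega_L$ and using \eqref{lamb} and \eqref{mass}, we find
\[
\mathcal F=\text{const}+\mathcal Q(h)+\int_{B^c}(\Psi^\rho-\Psi_L)\chi h=\text{const}+\mathcal Q(h)+O(\rho\delta).
\]
By \eqref{rot}, or by $\alpha=0$ in the odd case, $[0,T']$ is a union of at most $Cn$ intervals to which Lemma \ref{Lpath} applies. Hence \eqref{coer} gives
\[
\|h\|_2^2\le C(\delta^2+n\rho\delta)\le C\varepsilon^2/C_*\le\varepsilon^2/4
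\]
for large $C_*$. We may thus take $T'=T$, and $\|h(T)\|_{L^1\cap L^2}\le C\varepsilon$.
\end{proof}

\section{A branch of smooth dipoles}

We construct smooth dipoles near $\omega_L$ and vary their speed while keeping their distribution function fixed. See \cite{CS} for the parametrization of steady flows by distribution functions in an annulus. The essential point here is that the length of the branch is uniform.

\subsection{Smooth approximation}

Let $\mathcal S^k$ be the space of functions in $C^k(\overline{B_2})$ that are even in $x_1$ and odd in $x_2$. For small $r>0$, let $\mathcal U=\{\Psi\in\mathcal S^2\mid\|\Psi-\Psi_L\|_{C^2}<r\}$. The function $\Psi_L/x_2$ is radial, vanishes only on $\partial B$, and has radial derivative $-2$ there. The critical points of $\Psi_L$ are the extrema $\pm ir_0$ and the saddles $\pm1$, all of which are nondegenerate. So for $\Psi\in\mathcal U$ the set
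\[
D_\Psi=\{x\in B_2\mid x_2>0,\ \Psi>0\}
\]
is a small deformation of the half disk, and it is foliated by closed level curves around a single maximum. Their periods satisfy
\begin{equation}\label{period}
C^{-1}\le T(t)=\oint_{D_\Psi\cap\{\Psi=t\}}\frac{\dd s}{|\nabla\Psi|}\le C(1+|\log t|).
\end{equation}
Near the maximum this follows from uniform concavity. Near the corners of $D_\Psi$ we have $|\partial_1\Psi|\ge x_2\ge t/C$, which gives the logarithm. Elsewhere $|\nabla\Psi|\ge1/C$.

Let $a_\Psi(x)$ be the area enclosed by the level curve through $x\in D_\Psi$. Given $0\le\nu\in C_c^\infty(0,|D_\Psi|)$, define
\[
\mathcal R(\Psi)=\int_{a_\Psi}^\infty\nu(a)\dd a,\qquad m=\nu(a_\Psi)T(\Psi)\qquad\text{in }D_\Psi.
\]
We extend $\mathcal R(\Psi)$ oddly and $m$ evenly in $x_2$, and both by zero elsewhere. Then $\nabla\mathcal R(\Psi)=m\nabla\Psi$. Hence a solution of
\begin{equation}\label{steady}
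\Psi=G\mathcal R(\Psi)-(1-s)x_2
\end{equation}
gives a traveling wave $\mathcal R(\Psi)$ of speed $1-s$. It is smooth, because $\Psi\in C^k$ implies $\mathcal R(\Psi)\in C^k$.

\begin{lem}\label{Linit}
For small $\eta>0$ there are $\nu=\nu_\eta$, with $0\le\nu_\eta\le C$, and a solution $\Psi^\eta$ of \eqref{steady} with $s=0$, such that $\Psi^\eta\to\Psi_L$ in $C^2$ as $\eta\to0$. On
\[
\mathcal V=\{\Psi\in\mathcal U\mid\spt\nu_\eta\subset(0,|D_\Psi|)\}
\]
the weights $m$ are bounded in every $L^q$, $q<\infty$, uniformly in $\eta$. They converge to $\lambda1_B$ in $L^q$ as $\eta\to0$ and $\Psi\to\Psi_L$ in $C^2$.
\end{lem}

\begin{proof}
Let $M_L=\max_B\Psi_L$. Take a smooth function $f$ with $0\le f'\le\lambda$ such that $f=0$ on $(-\infty,\eta^2]$, $f'=\lambda$ on $[2\eta^2,M_L-2\eta]$, and $f'=0$ on $[M_L-\eta,\infty)$. Let $F(\Psi)$ be the odd extension of $f(\Psi)$ from the upper half of $B_2$. Then $\|F(\Psi_L)-\omega_L\|_2\le C\eta^{3/2}$.

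The operator $1-\lambda G1_B$ is invertible on $\mathcal S^0$, since $J_{n-1}(c_0)\ne0$ for odd $n$. For $\Psi=\Psi_L+\phi$, the equation $\Psi=GF(\Psi)-x_2$ reads
\[
\phi=(1-\lambda G1_B)^{-1}G\big[F(\Psi_L+\phi)-\omega_L-\lambda1_B\phi\big].
\]
For $\|\phi\|_\infty\le\eta^{5/4}$, we have $f'(\Psi_L+\phi)=\lambda1_B$ in the upper half of $B_2$, outside a set of measure $o(1)$ that is independent of $\phi$. So the bracket has Lipschitz constant $o(1)$ from $L^\infty$ to $L^2$, and there is a fixed point in this ball. Let $\Psi^\eta=\Psi_L+\phi$.

We have $F(\Psi^\eta)\to\omega_L$ uniformly, so $\Psi^\eta\to\Psi_L$ in $C^1$. Hence $F(\Psi^\eta)$ is supported in $B_{3/2}$ and is uniformly Lipschitz, and the convergence holds in $C^2$. Define $\nu_\eta(a)=f'(t)/T(t)$, where $t$ is the level of $\Psi^\eta$ that encloses the area $a$. This function is smooth and has compact support in $(0,|D_{\Psi^\eta}|)$, because $\max_B\Psi^\eta>M_L-\eta$. By construction $F(\Psi^\eta)=\mathcal R(\Psi^\eta)$.

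The bounds on $\nu_\eta$ and $m$ follow from \eqref{period} and the coarea formula. Areas and periods converge locally uniformly on the levels $0<t<M_L$, so $m\to\lambda1_B$ almost everywhere. This gives the last assertion.
\end{proof}

\subsection{Continuation}

Let $\Pi$ denote the time average along the closed streamlines of $\Psi\in\mathcal V$. Let $\mathcal X_\Psi$ be the space of functions $h$ on $\{m>0\}$ with $\|h\|_m^2=\int h^2/m<\infty$ and $\Pi h=0$. Put
\[
Q(h)=\|h\|_m^2-\int hGh.
\]
The variation of $a_\Psi$ in a direction $\phi$ is $T(\Psi)(\Pi\phi-\phi)$, so
\[
\mathcal R'(\Psi)\phi=m(\phi-\Pi\phi).
\]
Near $\spt m$ the streamlines are regular curves. Writing them as graphs, we see that this operator belongs to $\mathcal L(\mathcal S^k,C^{k-1})$ and depends continuously on $\Psi\in\mathcal V\cap\mathcal S^k$, for $k\ge2$. Thus $G\mathcal R$ is a $C^1$ map into $\mathcal S^k$, and its derivative is compact.

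\begin{lem}\label{Lunif}
There is $C>0$ such that, if $r$ and $\eta$ are small enough, every $\Psi\in\mathcal V$ has the following properties.

\noindent{\rm(i)} $Q(h)\ge C^{-1}\|h\|_m^2$ for all $h\in\mathcal X_\Psi$ satisfying \eqref{mom}.

\noindent{\rm(ii)} The operator $1-G\mathcal R'(\Psi)$ is invertible on $\mathcal S^2$. The solution of $\phi=G\mathcal R'(\Psi)\phi+x_2$ satisfies $\|\phi\|_{C^{1,1/2}}\le C$, and the derivative of $|D_\Psi|$ in the direction $\phi$ is positive.
\end{lem}

\begin{proof}
We argue by contradiction along sequences $\eta_k\to0$ and $\Psi_k\to\Psi_L$ in $C^2$. Let $h_k\in\mathcal X_{\Psi_k}$ have bounded norms. By Lemma \ref{Linit}, applied to $h_k=\sqrt{m_k}\,(h_k/\sqrt{m_k})$, a subsequence converges weakly in $L^{3/2}$ to some $h\in\mathcal X_L$, and
\begin{equation}\label{lsc}
\lambda^{-1}\|h\|_2^2\le\liminf\|h_k\|_{m_k}^2,\qquad\int h_kGh_k\to\int hGh.
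\end{equation}
If $\|h_k\|_{m_k}=1$ and $\limsup Q(h_k)\le0$, then $h\ne0$ and $Q_L(h)\le0$. So (i) follows from Lemma \ref{LQ}.

For $\phi\in\mathcal S^2$, the function $h=\mathcal R'(\Psi)\phi$ satisfies \eqref{mom} by symmetry, and $Q(h)=\int h(\phi-Gh)$. Hence $1-G\mathcal R'(\Psi)$ is injective, and so it is invertible. If $\phi=Gh+x_2$, then
\begin{equation}\label{Qh}
Q(h)=\int x_2h.
\end{equation}
By (i) we obtain uniform bounds, successively, for $\|h\|_m$, $\|\phi\|_\infty$, $\|h\|_4$ and $\|\phi\|_{C^{1,1/2}}$.

Along a subsequence, therefore, $\phi_k\to\phi=Gh+x_2$ in $C^1$. The derivatives of the areas satisfy
\[
\int_{\partial D_{\Psi_k}\cap\{x_2>0\}}\frac{\phi_k/x_2}{|\nabla(\Psi_k/x_2)|}\dd s\longrightarrow\frac12\int_0^\pi\frac{\phi(e^{i\theta})}{\sin\theta}\dd\theta=\frac\pi2\Big(1+\sum_{n\text{ odd}}b_n\Big),
\]
where $b_n=(2\pi n)^{-1}\int h\,r^n\sin n\theta\dd x$ are the sine coefficients of $Gh$ on $\partial B$. Lemma \ref{LQ}, \eqref{lsc} and \eqref{Qh} give $\|h_{\ge3}\|_2^2\le45\int x_2h=90\pi b_1$. By the Cauchy--Schwarz inequality,
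\[
\Big|\sum_{n=3,5,\dots}b_n\Big|^2\le90\pi b_1\sum_{n=3,5,\dots}\frac1{8\pi n^2(n+1)}\le\frac{90}{32}\Big(\frac{\pi^2}8-1\Big)b_1\le b_1.
\]
The limit is thus at least $\frac\pi2(1+b_1-\sqrt{b_1})\ge3\pi/8$. This proves (ii).
\end{proof}

\begin{prop}\label{Pbranch}
There are $s_0\in(0,1)$ and $C>0$, independent of small $\eta$, with the following properties. Equation \eqref{steady} has solutions $\Psi_s\in\mathcal V$, with $\Psi_0=\Psi^\eta$, that are smooth in $(s,x)$ for $s$ in a neighborhood of $[0,s_0]$. The dipoles $\omega_s=\mathcal R(\Psi_s)$ satisfy:

\noindent{\rm(i)} $\spt\omega_s\subset B_{3/2}$ and $\|\omega_s\|_{C^{1/2}}\le C$.

\noindent{\rm(ii)} The impulse $\mu(s)=\int x_2\omega_s$ has $\mu'>0$, and $\frac{\dd}{\dd s}E[\omega_s]=(1-s)\mu'$.

\noindent{\rm(iii)} If $h\in\mathcal X_{\Psi_s}$ and $\int x_1h=0$, then $Q(h)\ge0$. Equality holds only on the span of $\partial_1\omega_s$ and $\partial_2\omega_s$.
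\end{prop}

\begin{proof}
The implicit function theorem gives a branch in $\mathcal V$ on which $\partial_s\Psi_s$ is the function $\phi$ of Lemma \ref{Lunif}. Since $\nabla\omega_s=m\nabla\Psi_s$ is bounded in $L^4$, we have (i) and $\|\Psi_s\|_{C^{2,1/2}}\le C$. Interpolation with $\|\Psi_s-\Psi_0\|_{C^1}\le Cs$ gives $\|\Psi_s-\Psi_0\|_{C^2}\le Cs^{1/3}$. Moreover $|D_{\Psi_s}|$ increases with $s$. If $Cs_0^{1/3}\le r/4$ and $\|\Psi^\eta-\Psi_L\|_{C^2}\le r/4$, the branch therefore stays in a compact subset of $\mathcal V$ for $0\le s\le s_0$. So it extends beyond $s_0$.

The operator $1-G\mathcal R'(\Psi_s)$ is invertible on every $\mathcal S^k$, so the branch is $C^1$ with values in every $\mathcal S^k$. If it is $C^j$ with values in all these spaces, then difference quotients in the equation for $\phi$ show that the same is true of $\partial_s\Psi_s$. Hence the branch is smooth.

The function $h=\partial_s\omega_s$ is not zero, since $x_2$ is not constant on a closed streamline. So $\mu'=Q(h)>0$ by \eqref{Qh}. Also $\int hG\omega_s=\int h\Psi_s+(1-s)\mu'=(1-s)\mu'$. This proves (ii).

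Finally, the functions $\partial_j\omega_s=m\partial_j\Psi_s$ belong to $\mathcal X_{\Psi_s}$ and are orthogonal to $x_1$. They lie in the kernel of the bilinear form of $Q$, because $\partial_j\Psi_s-G\partial_j\omega_s$ is constant. Subtracting a combination of them from $h$, we can arrange \eqref{mom}. So (iii) follows from Lemma \ref{Lunif}(i).
\end{proof}

\section{Adiabatic motion}

We now place a dipole from Proposition \ref{Pbranch} and two radial vortices far from each other. We show that, for well-prepared data, the solution is described by finitely many parameters for a very long time. In this section and the next, $\eta$ and the circulation $\gamma>0$ of the radial vortices are fixed, and constants may depend on them.

\subsection{Contour coordinates}

Put $\mu_0=\mu(0)$ and $\mu_1=\mu(s_0)$. We parametrize the branch by its impulse, in a neighborhood of an interval $[\mu_-,\mu_+]$ with $0<\mu_-<\mu_0<\mu_1<\mu_+$, and write $W(\mu)>0$ for the speed. For $p\in\C$ with $\mu_-\le|p|\le\mu_+$, let $\omega^p$ be the rotated dipole with $\int x\omega^p=p$. Its velocity is $-iW(|p|)p/|p|$. Fix also
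\[
\varrho=\int1_{\{\pi|x|^2<a\}}\nu_*(a)\dd a,\qquad0\le\nu_*\in C_c^\infty(0,\pi),\qquad\int\varrho=1.
\]

There are four vortices, labelled $j\in\{+,-,1,2\}$: the two halves of the dipole and two copies of $\gamma\varrho$. They form the three groups $\{+,-\}$, $\{1\}$ and $\{2\}$, located at $X_0$, $X_1$ and $X_2$. For quantities attached to a group, the index $\pm$ is read as $0$. Let $\varsigma_-=-1$ and $\varsigma_j=1$ otherwise, and let
\[
\nu_+=\nu_\eta,\qquad\nu_-=\Big(1+\frac{\Gamma}{\int a\nu_\eta\dd a}\Big)\nu_\eta,\qquad\nu_1=\nu_2=\gamma\nu_*.
\]
The small parameter $\Gamma$ gives the dipole the total circulation $-\Gamma$.

A \emph{chart} for the $j$th vortex is an embedding $\Phi:I_j\times\R/\mathbb Z\to B_2$ with Jacobian $1$, such that the contour $\Phi(a,\cdot)$ encloses a domain $D_a$ of area $a$. Here $I_j\supset\spt\nu_j$ is an open interval, which we may shrink finitely many times. A chart determines the smooth vorticity
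\[
\omega^j=\varsigma_j\int1_{D_a}\nu_j(a)\dd a.
\]
The \emph{unperturbed} charts are action-angle coordinates. For $j=1,2$ we take $\sqrt{a/\pi}\,e^{2\pi i\theta}$. For $j=\pm$ the contours are the streamlines of $\omega^p$, and $\theta$ is the counterclockwise travel time from the outer intersection with the line $\R p$, divided by the period. We regard $\Phi$, $\varsigma$ and $\nu$ as functions on the disjoint union of the four cylinders.

A configuration is a point $z=(X_0,X_1,X_2,p)\in\C^4$. The charts will depend on it through
\[
y=(p,w),\qquad w=(w_{01},w_{02},w_{12},\Gamma),\qquad w_{jk}=-w_{kj}=\frac1{X_j-X_k}.
\]
We treat $w$ as an independent variable near $0\in\C^3\times\R$. We write $O_k$ for a smooth function of $y$ and the chart variables that vanishes to order $k$ at $w=0$. A velocity $\dot z=v=(v_0,v_1,v_2,v_p)$ induces the real vector field $\partial_v$ on $y$-space given by
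\[
\partial_vp=v_p,\qquad\partial_vw_{jk}=-w_{jk}^2(v_j-v_k),\qquad\partial_v\Gamma=0.
\]
Consider smooth families of charts $\Phi_y$ and velocities $V(y)$ such that, at $w=0$, the charts are unperturbed and $V=(-iW(|p|)p/|p|,0,0,0)$. Since $V_p=O_1$,
\begin{equation}\label{slow}
\partial_VO_k=O_{k+1}\qquad(k\ge0).
\end{equation}
Set $\omega_z=\sum_j\omega^j_y(\cdot-X_j)$. Up to constants, its stream function in the $j$th chart is
\[
\psi_y=\sum_k\int\mathcal G_{jk}(\Phi_y-x)\omega_y^k(x)\dd x.
\]
Here $\mathcal G_{jk}(x)=-(2\pi)^{-1}\log|x|$ within a group, and $\mathcal G_{jk}(x)=-(2\pi)^{-1}\log|1+w_{jk}x|$ otherwise. This expression is smooth in $y$, including at $w=0$.

The field $(D\Phi_y)^{-1}(v_j+\partial_v\Phi_y)$ is divergence free and has no flux through the circles $a=\text{const}$. It thus equals $(\partial_\theta\chi[v],-\partial_a\chi[v])$ for a function $\chi[v]$ that is real-linear in $v$. If the charts $X_j+\Phi_y$ move with $\dot z=v$, then a particle driven by a stream function $\psi$ obeys
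\begin{equation}\label{ham}
\dot a=\partial_\theta(\psi-\chi[v]),\qquad\dot\theta=-\partial_a(\psi-\chi[v]).
\end{equation}

Let $\PP$ remove the mean in $\theta$. Let $\mathcal H$ be the real Hilbert space of all $\xi=\PP\xi$ in $L^2(\nu\dd a\dd\theta)$. Its inner product depends on $\Gamma$, which is harmless because $\Gamma$ is constant in time. Define
\[
H_y=\psi_y-\chi[V],\qquad\Omega=-\varsigma\,\partial_a\!\int H_y\dd\theta,\qquad A=\Omega-\PP K,\qquad\J=-\varsigma\,\partial_\theta^{-1},
\]
where $K$ is the integral operator with kernel $\mathcal G_{jk}(\Phi_y(a,\theta)-\Phi_y(a',\theta'))$ with respect to $\nu\dd a'\dd\theta'$. On $\mathcal H$, the operator $A$ is bounded and symmetric, and $\J$ is bounded and skew-symmetric. The $y$-derivatives of the kernel are bounded, so $A$ is smooth in $y$. For the standard real basis $e_1,\dots,e_8$ of $\C^4$, put
\[
\chi_k=\PP\chi[e_k],\qquad\Xi_k=-\varsigma\,\partial_\theta\chi_k,\qquad\text{so that}\quad\chi_k=\J\Xi_k.
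\]
At $w=0$ these objects depend only on $p$. There $\PP H_y=0$, and $\Omega=1/T>0$ is the frequency of the streamline.

\begin{lem}\label{Lnondeg}
For small $w$, the matrix $(\la\chi_k,\Xi_l\ra)$ is invertible, and $A$ is coercive on $\{\chi_1,\dots,\chi_8\}^\perp$.
\end{lem}

\begin{proof}
It suffices to treat $w=0$, where the three groups decouple. Regard $h=\nu\xi$ as a function of $x$. Then $\la A\xi,\xi\ra=Q(h)$ with the weight $m=\nu T$, and $-\nu\Xi_k$ is the derivative of the vorticity in the direction $e_k$. Translations are generated by linear functions. So orthogonality to the corresponding $\chi_k$ means $\int xh=0$.

For the dipole, the moment $\int x\omega^p(x-X_0)\dd x=p$ does not depend on $X_0$. In the variables $(X_0,p)$ the matrix is therefore $\left(\begin{smallmatrix}0&M\\-M^t&*\end{smallmatrix}\right)$ with $M$ invertible. For a radial vortex it is $\pm\gamma\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

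If $\xi$ is orthogonal to all $\chi_k$, then $Q(h)\ge0$, with equality only for infinitesimal translations. For the dipole this is Proposition \ref{Pbranch}(iii). For a radial vortex it is a known argument, cf.\ \cite{GS}. On the angular frequency $n\ge1$, the operator $G$ has the positive kernel $(2n)^{-1}(\min(r,r')/\max(r,r'))^n$. For $n=1$, the function $-\varrho'/\sqrt m$ is a positive eigenfunction of $\sqrt mG\sqrt m$ on $\{m>0\}$ with eigenvalue $1$. So $1$ is the largest eigenvalue and is simple, and for $n\ge2$ the norm is at most $1/n$.

An infinitesimal translation lies in the span of the $\Xi_k$, so it vanishes if it is orthogonal to all $\chi_k$. Coercivity follows because $K$ is compact.
\end{proof}

\subsection{Approximate solutions}

\begin{lem}\label{Lapprox}
For every $N\ge1$, the families $\Phi_y$ and $V(y)$ can be chosen so that $\PP H_y=O_N$, and so that the following holds on $\{w_{01}=w_{02}=\Gamma=0\}$. The charts of the dipole are unperturbed. The functions $\omega^1_y$ and $\omega^2_y$ depend only on $w_{12}$, and they are rotated by the angle $\alpha$ when $w_{12}$ is replaced by $e^{-i\alpha}w_{12}$.
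\end{lem}

\begin{proof}
The choice that is independent of $w$ works for $N=1$. Suppose that $\PP H_y=O_k$, and let a superscript $0$ denote the value at $w=0$. By Lemma \ref{Lnondeg} there are unique $\xi\in\{\chi_l^0\}^\perp$ and $v\in\C^4$ such that
\[
A^0\xi+\PP\chi^0[v]=\PP H_y.
\]
We extend $\xi$ to the whole cylinders by $\Omega^0\xi=\PP(H_y-\chi^0[v]+K^0\xi)$. The operator $K^0$ is pseudodifferential of order $-2$ and depends smoothly on $p$, so $\xi$ is smooth in all variables. The coefficients of the equation do not depend on $w$. Hence $\xi=O_k$ and $v=O_k$.

Let $f=\varsigma\,\partial_\theta^{-1}\xi$, and let $\mathcal E$ be the time-one map of the field $(\partial_\theta f,-\partial_af)$. We replace $\Phi_y$ by $\Phi_y\circ\mathcal E$, which is again a chart because $\mathcal E$ is Hamiltonian. We also replace $V$ by $V+v$. Modulo $O_{k+1}$, this changes $H_y$ as follows. Composition with $\mathcal E$ adds $\partial_aH^0\,\partial_\theta f=-\Omega^0\xi$. The vorticity changes by $\nu\xi$, which adds $K^0\xi$. The change of $V$ adds $-\chi^0[v]$. The generator of $\partial_{V+v}\mathcal E$ is $O_{k+1}$ by \eqref{slow}. So the new residual is
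\[
\PP H_y-A^0\xi-\PP\chi^0[v]+O_{k+1}=O_{k+1}.
\]

Each step preserves the additional properties. Indeed, $\partial_V$ is tangent to $\{w_{01}=w_{02}=\Gamma=0\}$. On this set, by induction, $V_0$ and $V_p$ have their unperturbed values, the residual vanishes in the charts of the dipole, and it is independent of $p$ in the other two charts. The linear problem decouples the groups, so the same is true after the step. In the other two charts, every operation commutes with the substitution $w_{12}\mapsto e^{-i\alpha}w_{12}$, $V_j\mapsto e^{i\alpha}V_j$, $\Phi\mapsto e^{i\alpha}\Phi(a,\theta-\alpha/2\pi)$.
\end{proof}

\subsection{An adiabatic invariant}

From now on $L$ is large and $|w|\le C/L$. The point of the next estimate is that it contains no term of the form $L^{-1}\|\xi\|^2$.

\begin{lem}\label{Ladiab}
Let $\tilde A(y)\ge c>0$ be a smooth family of bounded symmetric operators on $\mathcal H$, and let $\dot z=V(y)+v(t)$. Suppose that $\xi(t)$ is bounded in $\mathcal H$, and that $u=\J\xi$ is Lipschitz with $u(0)=0$ and $\dot u=\tilde A\xi+g$. Then
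\[
\|u(t)\|^2\le C\log L\int_0^t\Big((L^{-N}+|v|)\|\xi\|^2+\|g\|\|\xi\|\Big)\dd t'.
\]
\end{lem}

\begin{proof}
Write $\partial=\partial_V$. By \eqref{slow}, $\|\partial^k\tilde A\|\le C_kL^{-k}$. For $\tau\in\R$ set
\[
\mathsf P=\tilde A-\tau\J,\qquad R_0=\mathsf P^{-1},\qquad R_{k+1}=R_0\J\partial R_k,\qquad R=\sum_{k<N}R_k.
\]
Since $\J$ is skew-symmetric, $\|R_0\|\le1/c$ and $R_0(\tau)^*=R_0(-\tau)$. The identity $\tau\J R_0=\tilde AR_0-1$ and its adjoint give
\begin{equation}\label{decay}
\|\J R_0\|+\|R_0\J\|\le C(1+|\tau|)^{-1}.
\end{equation}
We have $\partial R_0=-R_0(\partial\tilde A)R_0$ and $\partial_\tau R_0=R_0\J R_0$. So for $k\ge1$, both $R_k$ and $\partial R_{k-1}$ have the form $R_0\,O(L^{-k})\,R_0$, uniformly in $\tau$. The recursion gives
\begin{equation}\label{right}
\mathsf PR-\J\partial R=1-\J\partial R_{N-1}.
\end{equation}
It also says that the formal series $\sum\hbar^kR_k$ is a right inverse of $\mathsf P$ for the associative product $F\#F'=\sum_j\frac{\hbar^j}{j!}\partial_\tau^jF\,\partial^jF'$. Since $\mathsf P$ is invertible at order zero, it has a left inverse as well, and the two inverses coincide. Adding the coefficients of $\hbar^0,\dots,\hbar^{N-1}$ in the identity for the left inverse, we obtain
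\begin{equation}\label{left}
R\mathsf P=1-\partial_\tau S,\qquad S=\sum_{j\ge1,\ j+k<N}\frac1{j!}\,\partial_\tau^{j-1}R_k\,\partial^j\tilde A.
\end{equation}
Since $\la u,\xi\ra=0$, \eqref{right} and \eqref{left} yield
\begin{align*}
\la\partial R\,u,u\ra+\la Ru,\tilde A\xi\ra+\la R\tilde A\xi,u\ra
&=\la(\mathsf PR-\J\partial R)u,\xi\ra+\la R\mathsf P\xi,u\ra\\
&=\la\partial R_{N-1}u,u\ra-\partial_\tau\la S\xi,u\ra.
\end{align*}
Now define
\[
\mathcal N=\int_{|\tau|\le L^N}\la Ru,u\ra\dd\tau.
\]
Every term of $S$ begins with $R_0$, so $|\la S\xi,u\ra|\le CL^{-N}\|\xi\|^2$ at $\tau=\pm L^N$ by \eqref{decay}. The remaining terms in the time derivative of $\la Ru,u\ra$ are $\la\partial_vR\,u,u\ra+\la Rg,u\ra+\la Ru,g\ra$. Using \eqref{decay} again, we find
\[
|\dot{\mathcal N}|\le C\log L\,\big((L^{-N}+|v|)\|\xi\|^2+\|g\|\|\xi\|\big).
\]
Finally, $\la R_0u,u\ra=\la R_0u,\mathsf PR_0u\ra\ge c\|R_0u\|^2$, while $|\la R_ku,u\ra|\le CL^{-k}\|R_0(\tau)u\|\|R_0(-\tau)u\|$ for $k\ge1$. Hence
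\[
\mathcal N\ge\frac c2\int_{|\tau|\le L^N}\|R_0u\|^2\dd\tau\ge C^{-1}\|u\|^2,
\]
because $\|u\|\le C\|R_0u\|$ for $|\tau|\le1$.
\end{proof}

\subsection{Persistence}

Fix $N=600$ and $\Gamma=L^{-7}$, and let
\[
\mathcal Z=\{z\mid|X_j-X_k|>L/2\ \ (0\le j<k\le2),\ \ \mu_-<|p|<\mu_+\}.
\]

\begin{prop}\label{Ppersist}
Let $L$ be large, let $z(0)\in\mathcal Z$, and let $\zeta$ be the solution with $\zeta_0=\omega_{z(0)}$. There is a curve $z:[0,T^*]\to\overline{\mathcal Z}$, with $T^*\le L^{12}$ and either $T^*=L^{12}$ or $z(T^*)\in\partial\mathcal Z$, such that each of the four transported vortices $\zeta^j$ satisfies
\[
\spt\zeta^j\subset X_j+B_2,\qquad\|\zeta^j-\omega_y^j(\cdot-X_j)\|_\infty\le CL^{-300}\qquad\text{on }[0,T^*].
\]
\end{prop}

\begin{proof}
\emph{Step 1: the displacement.} Let $D_a(t)$ be the image under the flow of the domain enclosed by the initial contour with label $a\in\spt\nu$. In the chart $X_j+\Phi_y$, with coordinates $(b,\theta)$, put
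\[
\rho_a(b,\theta)=1_{D_a(t)}-1_{\{b<a\}},\qquad\xi(a,\theta)=\varsigma\int\rho_a(b,\theta)\dd b.
\]
We do not need the transported contours to be graphs. As long as they stay in the charts, $\xi$ belongs to $\mathcal H$ by conservation of area, and it is continuous in $(t,z)$. By Lemma \ref{Lnondeg} we can define smooth functions $\Lambda_k(y)$ by
\begin{equation}\label{Lambda}
\sum_k\la\chi_k,\Xi_l\ra\Lambda_k=\partial_V\chi_l-A\Xi_l.
\end{equation}
Let $z(t)$ be a solution of the ordinary differential equation
\[
\dot z=V(y)+v,\qquad v=\sum_k\la\xi,\Lambda_k\ra e_k.
\]
Put $e=L^{-300}$ and $T=L^{12}$, so that $L^{-N}=e^2$. We work on a subinterval $[0,T']$ of $[0,T]$ on which $z\in\overline{\mathcal Z}$, and on which every particle of every contour $a$ satisfies $|b-a|\le e$. It suffices to improve this last bound.

On this interval $\rho_a$ is supported in $|b-a|\le e$. Hence $\xi$, $v$ and $h=\zeta-\omega_z=\sum_j\varsigma_j\int\rho_a\nu_j\dd a$ are $O(e)$ in $L^\infty$, and so is $\nabla Gh$. Since the gradient of the logarithm is locally integrable, replacing $b$ by $a$ in the kernel gives
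\begin{equation}\label{Gh}
Gh(x)=-\frac1{2\pi}\sum_j\iint\log|x-X_j-\Phi_y(a,\theta)|\,\xi\,\nu_j\dd a\dd\theta+O(e^2),
\end{equation}
uniformly in $x\in\R^2$.

\emph{Step 2: the equation.} By \eqref{ham}, particles move with the Hamiltonian $H=H_y+Gh-\chi[v]$. Integrating the transport equation for $1_{D_a(t)}$ in $b$, we get
\[
\varsigma\,\partial_t\xi=\partial_\theta\Big(H(a,\theta)+\int\partial_bH(b,\theta)\,\rho_a\dd b\Big)
\]
in the sense of distributions. On the support of $\rho_a$ we have $\partial_bH=-\varsigma\Omega(a)+O(e)$. By Lemma \ref{Lapprox} and \eqref{Gh}, it follows that
\begin{equation}\label{xieq}
\frac{\dd}{\dd t}\J\xi=A\xi+\sum_k\la\xi,\Lambda_k\ra\chi_k+O(e^2).
\end{equation}
By the choice \eqref{Lambda}, the linear terms cancel in the derivative of $\la\xi,\chi_l\ra=-\la\J\xi,\Xi_l\ra$. Since $\xi(0)=0$, we obtain $|\la\xi,\chi_l\ra|\le CTe^2$. So \eqref{xieq} can be written as $\frac{\dd}{\dd t}\J\xi=\tilde A\xi+g$, where $\|g\|\le CTe^2$ and
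\[
\tilde A\xi=A\xi+\sum_k\big(\la\xi,\Lambda_k\ra\chi_k+\la\xi,\chi_k\ra\Lambda_k+C_0\la\xi,\chi_k\ra\chi_k\big).
\]
This operator is symmetric. By Lemma \ref{Lnondeg} it is coercive on $\mathcal H$ for a large constant $C_0$. Lemma \ref{Ladiab} now gives
\[
\|\J\xi\|\le T^2e^{3/2}.
\]

\emph{Step 3: the improved bound.} Since $\Lambda_k$ is smooth, $|v|\le C\|\J\xi\|$. Integrating by parts in $\theta$ in \eqref{Gh} and using H\"older's inequality, we find
\[
\|Gh\|_\infty\le C\|\J\xi\|_{L^4(\nu)}+Ce^2\le C\|\J\xi\|^{1/2}e^{1/2}+Ce^2\le CTe^{5/4}.
\]
Hence $\|\nabla Gh\|_\infty\le C\|Gh\|_\infty^{1/2}\|h\|_\infty^{1/2}\le CT^{1/2}e^{9/8}$. Altogether $|\dot b|=|\partial_\theta H|\le CT^2e^{9/8}$, and
\[
|b-a|\le CT^3e^{9/8}=CL^{-3/2}e\le e/2.\qedhere
\]
\end{proof}

\section{Instability of the Lamb dipole}

It remains to choose the initial configuration. Put $\varpi(\mu)=W(\mu)/\mu$, and assume that $\gamma$ is so small that
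\begin{equation}\label{gamma}
\frac{\gamma^2|\varpi'|}{4\pi W\varpi}<\frac12\qquad\text{on }[\mu_-,\mu_+].
\end{equation}
For a parameter $\ell_0\in[L,L+1]$, we apply Proposition \ref{Ppersist} with the initial values
\begin{equation}\label{init}
X_1=-X_2=\frac{\ell_0}2,\qquad X_0=x_0-3i,\qquad p=i\mu_0,\qquad\text{where }x_0=\sqrt{\frac\gamma2}\,L^{9/2}.
\end{equation}
Below, $f\asymp g$ means $C^{-1}g\le f\le Cg$. All estimates as $L\to\infty$ are uniform in $\ell_0$ and in time.

\subsection{The path of the dipole}

Let $\zeta^d=\zeta^++\zeta^-$ and $\zeta^c=\zeta^1+\zeta^2$. Let $X$, $Y_1$, $Y_2$ and $Y$ be the centroids of $\zeta^+$, $\zeta^1$, $\zeta^2$ and $\zeta^c$. Set
\begin{gather*}
D=|X|,\qquad P=\int x\zeta^d,\qquad\tilde p=\int(x-X)\zeta^d=P+\Gamma X,\\
I=\int|x-Y|^2\zeta^c,\qquad\vartheta=\arg(Y_1-Y_2),\qquad\beta=\arg(P/\tilde p).
\end{gather*}
Arguments are continued in time from their principal values. These quantities are defined by the Euler solution alone, so they are continuous in $(t,\ell_0)$.

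Let $\mathsf e(|p|)=E[\omega^p]$, so that $\mathsf e'=W$ by Proposition \ref{Pbranch}(ii). Put
\[
C_1=2\gamma\exp\big(4\pi\gamma^{-2}(\mathsf e(\mu_1)-\mathsf e(\mu_0))\big).
\]
We work on the largest interval $[0,T_1]\subset[0,T^*]$ on which $I\le C_1L^2$. There $\ell=|X_1-X_2|\asymp L$ and $I\asymp L^2$.

By Proposition \ref{Ppersist} and Lemma \ref{Lapprox}, the following holds up to errors $O(|w_{01}|+|w_{02}|+\Gamma)$ in $L^\infty$:
\begin{equation}\label{shape}
\zeta^d=\omega^p(\cdot-X_0),\qquad\zeta^c\in\mathcal O\big(\varrho^1_{1/\ell}(\cdot-\ell/2)+\varrho^2_{1/\ell}(\cdot+\ell/2)\big).
\end{equation}
Here $\varrho^j_s$ is smooth in $s$, has integral $\gamma$, and equals $\gamma\varrho$ at $s=0$.

\begin{prop}\label{Pode}
On $[0,T_1]$ we have $C^{-1}L^2\le D\le C\Gamma^{-1}$, $\tilde p=p+O(D^{-1})$, and
\begin{gather}
|P|^2-|\tilde p|^2=\Gamma(I+O(L)),\label{Pp}\\
\dot X=-iW(|\tilde p|)\frac{\tilde p}{|\tilde p|}+O(D^{-1}),\qquad|\dot P|\le CD^{-2},\label{XP}\\
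\dot\beta=\Gamma\big(\varpi(|P|)+O(D^{-1}+\Gamma L^2)\big),\label{beta}\\
\dot I=\frac{2I}\pi\im\frac{Pe^{2i\vartheta}}{X^3}+O(\Gamma L^2D^{-2}+LD^{-3}).\label{Idot}
\end{gather}
Moreover, there are smooth functions $\sigma$ and $\mathsf f$ such that
\begin{gather}
\dot\vartheta=\sigma(I)+O(L^{-1}D^{-1}),\label{theta}\\
\mathsf e(|P|)+\mathsf f(I)=E[\zeta_0]+O(L^{-5})\qquad\text{when }D\asymp\Gamma^{-1},\label{energy}
\end{gather}
and, up to factors $1+O(I^{-1/2})$,
\begin{equation}\label{sf}
\sigma(I)=\frac{\gamma^2}{2\pi I},\qquad\frac{\sigma'(I)}{\sigma(I)}=-\frac1I,\qquad\mathsf f'(I)=-\frac{\gamma^2}{4\pi I}.
\end{equation}
\end{prop}

\begin{proof}
The quantities $P+2\gamma Y$ and
\[
\int|x|^2\zeta=2X\cdot\tilde p-\Gamma|X|^2+2\gamma|Y|^2+I+O(1)
\]
are conserved. At $t=0$ we have $X=x_0+O(1)$, $\tilde p=i\mu_0+O(1/x_0)$ and $I=\Gamma x_0^2+O(L)$. So the two quantities are $O(1)$ and $O(L)$, respectively. Since
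\[
|P|^2-|\tilde p|^2=-\Gamma(2X\cdot\tilde p-\Gamma|X|^2)=\Gamma\big(2\gamma|Y|^2+I+O(L)\big)
\]
and $|Y|\le C(1+|P|)$, both $P$ and $Y$ are bounded. This proves \eqref{Pp}. The bounds on $D=|\tilde p-P|/\Gamma$ follow. In particular the errors in \eqref{shape} are $O(D^{-1})$, which gives the formulas for $\tilde p$ and $\dot X$. Next,
\[
\dot P=\int\zeta^d\,\nabla^\perp G\zeta^c=O(\Gamma D^{-1}+D^{-2}),\qquad
\dot\beta=\Gamma\im\Big(\frac{X\dot P}{P\tilde p}-\frac{\dot X}{\tilde p}\Big).
\]
These identities give \eqref{XP} and \eqref{beta}.

The complex conjugate of the velocity induced by the dipole is $U(x)=(2\pi i)^{-1}\int\zeta^d(x')(x-x')^{-1}\dd x'$. For $|x|\le CL$ it is holomorphic, and an expansion around $x'=X$ gives
\[
U'(x)=\frac P{\pi iX^3}+O(\Gamma D^{-2}+LD^{-4}).
\]
The self-interaction of $\zeta^c$ does not change $I$, so $\dot I=2\re\int(x-Y)(U(x)-U(Y))\zeta^c$. Since $\int(x-Y)^2\zeta^c=Ie^{2i\vartheta}+O(L)$, we obtain \eqref{Idot}.

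Finally, consider the model pair in \eqref{shape} on its own. Its moment of inertia divided by $\ell^2$, the angular velocity of its centroids multiplied by $\ell^2$, and its energy plus $(2\pi)^{-1}\gamma^2\log\ell$ are smooth functions of $1/\ell$. The first two equal $\gamma/2$ and $\gamma/\pi$ at $1/\ell=0$. Expressing the angular velocity and the energy in terms of the moment of inertia, we obtain functions $\sigma$ and $\mathsf f$ that satisfy \eqref{sf}. For the true solution, $Y_1-Y_2$ and $\dot Y_1-\dot Y_2$ differ from their model values by $O(D^{-1})$, and $I$ differs by $O(L^2D^{-1})$. This gives \eqref{theta}. When $D\asymp\Gamma^{-1}$, we have $E[\zeta^d]=\mathsf e(|P|)+O(\Gamma L^2)$, while $E[\zeta^c]-\mathsf f(I)$ and $\int\zeta^dG\zeta^c$ are $O(\Gamma\log L)$. This gives \eqref{energy}.
\end{proof}

\subsection{The return map}

By \eqref{beta}, $\dot\beta\asymp\Gamma$. The initial value is $\beta(0)=\beta_0+O(\Gamma)$, where $\beta_0=\arctan(\Gamma x_0/\mu_0)$ is small, positive and independent of $\ell_0$. Put $t_0=0$, and define $t_n$ by $\beta(t_n)=2\pi n$ for $n=\frac12,1,\frac32,\dots$. By \eqref{Pp}, $\Gamma D\asymp\Gamma L^2+\operatorname{dist}(\beta,2\pi\mathbb Z)$. Thus, for integers $n\ge1$,
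\begin{equation}\label{dist}
D\asymp L^2+|t-t_n|\quad\text{on }[t_{n-1/2},t_{n+1/2}],\qquad D\asymp x_0+t\quad\text{on }[0,t_{1/2}].
\end{equation}
In particular, $P$ and $I$ change by $O(L^{-2})$ during one revolution. For integers $n$ we set
\[
q_n=|P(t_{n+1/2})|,\qquad I_n=I(t_{n+1/2}),\qquad\varphi_n=2(\vartheta-\arg P)(t_n),\qquad\Theta_n=\frac{4\pi\sigma(I_n)}{\Gamma\varpi(q_n)}.
\]
Note that $\Theta_n\asymp L^5$.

\begin{prop}\label{Pmap}
For $n\ge1$, as long as the times involved lie in $[0,T_1]$,
\begin{align}
\varphi_{n+1}-\varphi_n&=\Theta_n+O(1),\qquad\varphi_1=\Big(1-\frac{\beta_0}{2\pi}\Big)\Theta_0+O(1),\label{map1}\\
I_n-I_{n-1}&=-k_n\sin\varphi_n+o(L^{-2}),\qquad k_n\asymp L^{-2},\label{map2}\\
\Theta_n-\Theta_{n-1}&=K_n\sin\varphi_n+o(L),\qquad K_n\asymp L.\label{map3}
\end{align}
\end{prop}

\begin{proof}
On $[t_n,t_{n+1}]$, $n\ge0$, the estimates \eqref{XP}, \eqref{Idot} and \eqref{dist} give
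\begin{equation}\label{var}
|P|=q_n+O(D^{-1}),\qquad I=I_n+O(L^2D^{-2}),\qquad\int_{t_n}^{t_{n+1}}\frac{\dd t}D\le C\log L.
\end{equation}
Integrating \eqref{beta} and \eqref{theta}, we find
\[
t_{n+1}-t_n=\frac{\beta(t_{n+1})-\beta(t_n)}{\Gamma\varpi(q_n)}+O(L^2),\qquad\varphi_{n+1}-\varphi_n=2\sigma(I_n)(t_{n+1}-t_n)+o(1).
\]
This proves \eqref{map1}.

Now let $q=q_{n-1}$, $W=W(q)$, $\sigma=\sigma(I_{n-1})$ and $d=I_{n-1}/(2q)$. At the time $t_n$ the vectors $P$ and $\tilde p$ point in the same direction. By \eqref{Pp}, \eqref{XP} and \eqref{theta}, for any fixed $R$ and $|\tau|\le RL^2$,
\[
X(t_n+\tau)=-\frac{P(t_n)}{|P(t_n)|}(d+iW\tau)+o(L^2),\qquad\vartheta(t_n+\tau)=\vartheta(t_n)+\sigma\tau+o(1).
\]
We integrate \eqref{Idot} over $[t_{n-1/2},t_{n+1/2}]$. The error terms contribute $O(L^{-3})$, and the times $|\tau|>RL^2$ contribute $O(R^{-2}L^{-2})$. Therefore
\[
I_n-I_{n-1}=-\frac{2qI_{n-1}}\pi\im\Big(e^{i\varphi_n}\int_\R\frac{e^{2i\sigma\tau}}{(d+iW\tau)^3}\dd\tau\Big)+o(L^{-2}).
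\]
Since $\sigma$, $d$ and $W$ are positive, the residue theorem shows that the integral equals $4\pi\sigma^2W^{-3}e^{-2\sigma d/W}$. We have $\sigma\asymp L^{-2}$ and $\sigma d\asymp1$, so \eqref{map2} follows.

By \eqref{energy} and \eqref{sf},
\[
q_n-q_{n-1}=\frac{\gamma^2}{4\pi W}\,\frac{I_n-I_{n-1}}{I_{n-1}}+o(L^{-4}).
\]
Hence
\[
\log\frac{\Theta_n}{\Theta_{n-1}}=-\Big(1+\frac{\gamma^2\varpi'(q)}{4\pi W\varpi(q)}\Big)\frac{I_n-I_{n-1}}{I_{n-1}}+o(L^{-4}).
\]
Together with \eqref{gamma} and \eqref{map2}, this gives \eqref{map3}.
\end{proof}

\subsection{Choice of the phases}

\begin{lem}\label{Lselect}
For every large $L$ there are $\ell_0\in[L,L+1]$ and $T\le T_1$ such that $|p(T)|=\mu_1+o(1)$.
\end{lem}

\begin{proof}
Choose constants with $c_2L\le K_n\le C_2L$, and fix $b\in(0,\pi/2)$ with $C_2\sin b\le c_2/2$. A \emph{window} is a translate of $[-\pi/2,-b]$ by a multiple of $2\pi$. Suppose that no $q_n$ reaches $\mu_1$ within $[0,T_1]$, for any $\ell_0$. We construct nested compact intervals $\mathcal J_n\subset[L,L+1]$ on which $t_n<T_1$, such that $\varphi_n$ maps $\mathcal J_n$ onto a window. Note that $t_n$ and $\varphi_n$ are continuous in $\ell_0$, because $\dot\beta>0$.

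Since $P$ and $I$ change by $O(L^{-2})$ during a revolution, $t_1<T_1$ for all $\ell_0$. By \eqref{shape}, \eqref{Pp} and \eqref{var}, $q_0=\mu_0+O(L^{-4})$, and the values of $I_0$ at $\ell_0=L$ and $\ell_0=L+1$ differ by an amount $\asymp L$. The corresponding values of $\Theta_0$, and hence of $\varphi_1$, differ by an amount $\asymp L^4$. The intermediate value theorem gives $\mathcal J_1$.

Suppose that $\mathcal J_1,\dots,\mathcal J_n$ have been found, and let $\ell_0\in\mathcal J_n$. By \eqref{map2}, $I_j-I_{j-1}\ge C^{-1}L^{-2}$ for $1\le j<n$. Hence
\begin{equation}\label{count}
n\le CL^4,\qquad t_n\le CL^{11}.
\end{equation}
By \eqref{energy} and \eqref{sf},
\[
\mathsf e(q_{n-1})-\mathsf e(\mu_0)=\frac{\gamma^2}{4\pi}\log\frac{I_{n-1}}{I_0}+o(1).
\]
So $\mu_0-o(1)\le q_{n-1}<\mu_1$ and $I_0\le I_{n-1}\le C_1L^2/3$. These bounds change only by $O(L^{-2})$ during the next two revolutions. Hence $z$ stays in $\mathcal Z$, $I$ stays below $C_1L^2$, and $t_{n+1}<T_1$.

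On $\mathcal J_n$, each of $\varphi_1,\dots,\varphi_n$ stays in one window. By \eqref{map1}, the oscillation of $\Theta_{n-1}$ on $\mathcal J_n$ is therefore $O(1)$. Moreover,
\[
\varphi_{n+1}=\varphi_n+\Theta_{n-1}+K_n\sin\varphi_n+o(L).
\]
The term $K_n\sin\varphi_n$ is at most $-c_2L$ at one point of $\mathcal J_n$, and at least $-c_2L/2$ at another. So the range of $\varphi_{n+1}$ has length at least $c_2L/4$. It contains a window, and we obtain $\mathcal J_{n+1}$.

The construction never stops, which contradicts \eqref{count}. Hence, for some $\ell_0$, there is a first $n$ with $q_n\ge\mu_1$. Then $q_n=\mu_1+o(1)$, and we take $T=t_{n+1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Proposition \ref{Pbranch}(i), the dipoles $\omega_{s_0}$ converge uniformly to some $\omega_*$ along a sequence $\eta\to0$. The limit is a traveling wave of speed $1-s_0$. It has the same $L^p$-norms as $\omega_L$, because $\omega_{s_0}$ is a rearrangement of $\omega_0$, and $\omega_0\to\omega_L$ uniformly.

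Given $\delta$, choose $\eta$ in this sequence so small that $\|\omega_0-\omega_L\|_\infty+\|\omega_{s_0}-\omega_*\|_\infty\le\delta/100$. Then choose $\gamma$ small, and finally $L$ large. Take the solution given by Lemma \ref{Lselect}, and translate it so that $X_0(0)=0$.

As $L\to\infty$, the function $\zeta^d(0)$ tends uniformly to $\omega_0$, and its two halves stay in their open half-planes. By \eqref{init}, $\zeta^c(0)$ is nonnegative and supported in $\{1\le x_2\le5\}$. Its norm in $L^1\cap L^\infty$ is at most a fixed multiple of $\gamma$, at all times. This gives \eqref{data}. At the time $T$, \eqref{shape} shows that $\zeta^d$ is within $o(1)$ of $\mathcal O(\omega_{s_0})$ in $L^1\cap L^\infty$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The set $\mathcal L$ is closed in $L^2$, since an $L^2$-bounded sequence in it whose position or scale degenerates tends weakly to $0\in\mathcal L$. An element of $\mathcal L$ with the same $L^1$- and $L^\infty$-norms as $\omega_L$ travels with speed $1$. A nonzero compactly supported vorticity cannot travel with two different velocities, so $\omega_*\notin\mathcal L$. The assertion follows from Theorem \ref{T3} with $\varepsilon_0=\frac12\inf_{\omega\in\mathcal L}\|\omega_*-\omega\|_2$.
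\end{proof}

\end{document}
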